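\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{titlesec}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\titleformat{\section}{\normalfont\large\bfseries\centering}{\thesection.}{0.35em}{}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\newcommand{\V}{\mathcal V}
\newcommand{\Xb}{\overline X}
\DeclareMathOperator{\SU}{SU}
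\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\title{Rational curves and the sharp ample slope\\ of Picard modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In each dimension $n\geq2$, Memariansorkhabi and Yeung found infinitely many commensurability classes of ball quotients in which some smooth toroidal compactification $(\Xb,D)$ carries a rational curve of canonical degree $n-3$. We show that this happens in every noncompact arithmetic class, with arbitrarily many disjoint curves.

We then prove that these curves are extremal, for all imaginary quadratic fields outside a finite set that depends neither on $n$ nor on the neat arithmetic lattice. If the field has discriminant $-\Delta$ with $\Delta>\pi^8$, then $K_{\Xb}+D-rD$ is ample for $0<r<(n+1)/4$. This range is optimal in each commensurability class, and the curves of degree zero at the endpoint are exactly the totally geodesic four-punctured spheres. If $\Delta>(2\pi)^8$, then $\Xb$ has only finitely many rational curves, and all of them are modular curves.
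\end{abstract}

\section*{Introduction}

Throughout, $X=\Gamma\backslash\B^n$ is the quotient of the complex ball of dimension $n\geq2$ by a neat nonuniform lattice, $\Xb$ is its toroidal compactification, and $D=\Xb\setminus X$. We study two related questions: which rational curves lie on $\Xb$, and for which $r>0$ the divisor $K_{\Xb}+D-rD$ is ample.

For surfaces, Di Cerbo and Stover \cite[Theorem~1.2]{DS} proved ampleness for $r<3/4$. The exceptional curve of Hirzebruch's example \cite{Hir} shows that this is optimal. For $n\geq3$, Di Cerbo and Di Cerbo \cite[Theorem~1.1]{DD} obtained the range $r<1$. Bakker and Tsimerman \cite[Theorem~A]{BT} proved ampleness for $r<(n+1)/2\pi$ in every dimension.

Memariansorkhabi and Yeung \cite{MY} recently showed that $r=1$ is allowed when $n\geq4$. Their main theorem concerns rational curves. For each $n\geq2$ and each prime $p\equiv1\pmod{12}$, they construct a Picard modular variety over $\Q(i\sqrt p)$ that contains a totally geodesic four-punctured sphere. Its closure is a smooth rational curve $C$ with $K_{\Xb}\cdot C=n-3$. Our first result extends this from an infinite family to all arithmetic commensurability classes.

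\begin{maintheorem}\label{thm:existence}
Let $n\geq2$, $s\geq1$ and $k\in\{4,6,8,10,12\}$. Every commensurability class of noncompact arithmetic ball quotients of dimension $n$ contains a neat congruence quotient $X$ such that $\Xb$ contains $s$ pairwise disjoint smooth rational curves $C$ with the following properties. The curve $C\cap X$ is totally geodesic, $C$ meets $D$ transversely in $k$ points lying on $k$ different components, and
\[
K_{\Xb}\cdot C=\tfrac12(n-1)k-(n+1).
\]
For $k=4$ this degree is $n-3$, and $C\cap X$ can be chosen to be any of $Y(3)$, $Y_0(8)$, $Y_1(5)$, $Y_1(6)$.
\end{maintheorem}

In particular, every such class of threefolds has a member for which $K_{\Xb}$ is not ample. In any dimension, a curve with $k=4$ has degree $n+1-4r$ with respect to $K_{\Xb}+D-rD$, so it obstructs ampleness at $r=(n+1)/4$. Our main result says that no obstruction appears earlier, once finitely many fields are set aside.

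\begin{maintheorem}\label{thm:slope}
Let $X$ be a neat Picard modular variety of dimension $n\geq2$ over a field of discriminant $-\Delta$, where $\Delta>\pi^8=9488.5\ldots$. Then
\[
K_{\Xb}+D-rD\quad\text{is ample for}\quad 0<r<\frac{n+1}{4}.
\]
For $r=(n+1)/4$ this divisor is nef and big. The curves on which it has degree zero are exactly the closures of the totally geodesic four-punctured spheres in $X$, and it is ample if there are none. These curves are smooth, pairwise disjoint and finite in number, and their open parts are isomorphic to $Y(3)$, $Y_0(8)$, $Y_1(5)$ or $Y_1(6)$.
\end{maintheorem}

The lattice is not assumed to be a congruence subgroup. By Theorem~\ref{thm:existence}, the constant $(n+1)/4$ cannot be increased in any commensurability class. The range agrees with those of \cite{DS,DD} for $n=2,3$, and it is larger than those of \cite{BT,MY} for every $n\geq4$. For $n=3$ the theorem is a converse to the examples of \cite{MY}: the canonical bundle fails to be ample only if $X$ contains a totally geodesic four-punctured sphere.

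With a larger bound on $\Delta$ we can describe all the rational curves.

\begin{maintheorem}\label{thm:all-rational}
Let $X$ be a neat Picard modular variety of dimension $n\geq2$ with $\Delta>(2\pi)^8$. Then $\Xb$ has only finitely many rational or elliptic curves not contained in $D$. They are smooth, pairwise disjoint, transverse to $D$, and totally geodesic in $X$. If $X$ is a congruence quotient, every rational curve meets $D$ in $4$, $6$, $8$, $10$ or $12$ points.
\end{maintheorem}

Thus the list of degrees in Theorem~\ref{thm:existence} is complete for congruence quotients over these fields. Some fields have to be excluded from Theorem~\ref{thm:all-rational}: for $\Delta=7$ we construct, in every dimension, a rational curve that is not totally geodesic (Proposition~\ref{prop:seven}).

Theorems~\ref{thm:slope} and~\ref{thm:all-rational} come from one positivity statement. It also takes into account a full level structure $M\geq1$, where $M=1$ means that no condition is imposed on the lattice.

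\begin{maintheorem}\label{thm:positivity}
Let $X$ be a neat Picard modular variety of dimension $n\geq2$ with level structure $M$, and let
\[
0<r<\frac{(n+1)M\Delta^{1/8}}{4\pi}.
\]
Then $K_{\Xb}+D-rD$ is big, and it has positive degree on all but finitely many irreducible curves. The exceptions are smooth, pairwise disjoint, totally geodesic modular curves transverse to $D$.
\end{maintheorem}

We prove Theorems~\ref{thm:slope} and~\ref{thm:all-rational} under the more general hypotheses $M\Delta^{1/8}>\pi$ and $M\Delta^{1/8}>2\pi$. So Theorem~\ref{thm:slope} holds over every imaginary quadratic field when $M\geq3$, and Theorem~\ref{thm:all-rational} applies to the examples of \cite{MY} as soon as $p\geq97$. We do not know whether the range $r<(n+1)/4$ is valid for all neat lattices. For $n\geq4$, our method leaves open the arithmetic lattices with $M\Delta^{1/8}<\pi$, which belong to finitely many fields, and it says nothing about nonarithmetic lattices.

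\subsection*{Strategy of proof}

For Theorem~\ref{thm:existence} we follow the construction of \cite{MY}, including their computation of the stabilizer and their use of an involution. We replace their level-$3$ group by the product of a subgroup of $\SL_2(\Z)$ with an arbitrarily deep principal congruence subgroup. Automorphisms of the quotient then produce many copies of the curve.

For Theorem~\ref{thm:positivity} we start from the idea of Bakker and Tsimerman \cite[\S3]{BT}, who replace the Bergman potential on a horoball by a linear function of the height. Their horoballs have to be disjoint, and this is what limits $r$. We use larger horoballs and let them overlap. The trace of a product of three vertical translations is an integer of the field, so its imaginary part is zero or at least $\sqrt\Delta/2$ in absolute value. As a result, the potential can fail to be plurisubharmonic only near a family of complex geodesics that are far from one another. Around each of them we substitute an explicit potential with a logarithmic pole. A curve of nonpositive degree must lie in the polar set, and there the degree is given by Gauss--Bonnet.

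Singular potentials of this general kind go back to Hwang and To \cite{HT}. Repulsion between special subvarieties was combined with volume estimates by Bakker and Tsimerman \cite{BT16}, and by Li \cite{Li} for compact Shimura surfaces of large discriminant.

\subsection*{Organization of the paper}

Section~\ref{sec:modular} describes the modular curves on $\Xb$, and Section~\ref{sec:existence} proves Theorem~\ref{thm:existence}. Section~\ref{sec:separation} contains the arithmetic estimates. In Section~\ref{sec:metric} we construct the singular metric and prove Theorem~\ref{thm:positivity}. Theorems~\ref{thm:slope} and~\ref{thm:all-rational} are deduced in Section~\ref{sec:main}, which ends with the example for $\Delta=7$.

\section*{Notation and conventions}

Let $K\subset\C$ be an imaginary quadratic field of discriminant $-\Delta$, and let $H$ be a Hermitian matrix over $K$ of signature $(1,n)$. We put $h(x,x')=x'^*Hx$ and $Q(x)=h(x,x)$. On a negative definite subspace we write $\|x\|^2=-Q(x)$. The ball $\B$ is the set of lines in the cone $\{Q>0\}$, and functions on $\B$ are viewed as functions on this cone.

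A \emph{Picard modular variety} is a quotient $X=\Gamma\backslash\B$, where $\Gamma\subset\PU(H)$ is commensurable with the image of $\SU(H,\OO_K)$. Every noncompact arithmetic ball quotient of dimension $n\geq2$ has this form; see \cite{ES}. The \emph{cusp lines} of $\Gamma$ are the isotropic lines defined over $K$. Write
\[
\Gamma_H(M)=\{\gamma\in\SU(H,\OO_K):\gamma\equiv I\pmod{M\OO_K}\}.
\]
We call $X$ a \emph{congruence quotient} if $\Gamma$ contains the image of some $\Gamma_H(M)$. For $M\geq2$, we say that $X$ has \emph{level structure $M$} if $\Gamma$ is contained in the image of $\Gamma_H(M)$. By convention every $X$ has level structure $1$. The symbols $\Gamma(N)$, $\Gamma_0(N)$, $\Gamma_1(N)$ denote the usual subgroups of $\SL_2(\Z)$, and $Y(N)$, $Y_0(N)$, $Y_1(N)$ the corresponding quotients of the upper half-plane $\HH$.

We call $X$ \emph{neat} if $\Gamma$ is neat, for example if it is the image of a neat matrix group. Only two consequences are used: $\Gamma$ is torsion-free, and its parabolic elements are unipotent. The variety $\Xb$ is then smooth and projective, and $D$ is a disjoint union of abelian varieties. Set
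\[
L=\frac1{n+1}(K_{\Xb}+D).
\]
The class $L|_D$ is numerically trivial, $-D|_D$ is ample, and $L-tD$ is ample for small $t>0$; see \cite[\S2 and Theorem~A]{BT}.

Let $C\not\subset D$ be an irreducible curve whose normalization has genus $g$ and has $k$ points over $D$. By \cite{Mum}, the number $4\pi L\cdot C$ is the area of $C\cap X$ in the metric of holomorphic sectional curvature $-1$. The Schwarz lemma and Gauss--Bonnet therefore give
\begin{equation}\label{eq:schwarz}
0<2L\cdot C\leq 2g-2+k,
\end{equation}
with equality on the right if $C\cap X$ is totally geodesic.

\section{Cusps and modular curves}\label{sec:modular}

In this section $X$ is a neat Picard modular variety. We fix coordinates at the cusps and determine the possible modular curves of genus zero.

\paragraph{Coordinates at a cusp.}
For a nonzero isotropic vector $v\in\C^{n+1}$, define a nilpotent endomorphism and a height function by
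\[
E_v(x)=-i\,h(x,v)\,v,\qquad y_v(x)=\frac{Q(x)}{2|h(x,v)|^2}.
\]
Neither changes when $v$ is multiplied by a scalar of modulus one. Choose an isotropic vector $v'$ with $h(v',v)=1$. If $h(x,v)\neq0$, write
\[
\frac{x}{h(x,v)}=v'-izv+\xi,\qquad z\in\C,\quad \xi\in\{v,v'\}^\perp\simeq\C^{n-1}.
\]
In these coordinates
\begin{equation}\label{eq:height}
y_v=\im z-\tfrac12\|\xi\|^2,
\end{equation}
and for real $t$ the matrix $I+tE_v\in\SU(H)$ is the vertical translation $z\mapsto z+t$.

Suppose that $\C v$ is a cusp line. Its stabilizer in $\Gamma$ acts on $\xi$ through a lattice of translations. The kernel of this action is generated by $I+t_vE_v$ for some $t_v>0$. The functions $\xi$ and $q=\exp(2\pi iz/t_v)$ are local coordinates on $\Xb$, in which $D=\{q=0\}$. Some power of $I+t_vE_v$ lies in $\SU(H,\OO_K)$, so $t_vE_v$ has entries in $K$.

Let $W\subset\C^{n+1}$ be a plane of signature $(1,1)$. Its positive lines form a complex geodesic $\B_W$. We write $x=x_W+x^\perp$ for the decomposition along $W\oplus W^\perp$. If $v\in W$, then $W$ is spanned by $v$ and $v'+\xi_W$ for a unique $\xi_W$, and $\B_W=\{\xi=\xi_W\}$. When $h(x,v)=1$, the vectors $x^\perp$ and $\xi(x)-\xi_W$ differ by a multiple of $v$. Hence
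\begin{equation}\label{eq:perp}
\|x^\perp\|^2=|h(x,v)|^2\,\|\xi(x)-\xi_W\|^2\qquad\text{whenever }h(x,v)\neq0.
\end{equation}

\paragraph{Modular curves.}
A \emph{rational plane} is a plane $W$ spanned by two cusp lines. A change of basis over $K$ affects neither the commensurability class nor the congruence property. After such a change, $W=\Span_\C\{e_1,e_2\}$ and
\begin{equation}\label{eq:adapted}
H=\begin{pmatrix}0&i\sqrt\Delta\\-i\sqrt\Delta&0\end{pmatrix}\oplus H',
\end{equation}
with $H'$ negative definite. The elements of $\SU(H)$ acting trivially on $W^\perp$ are then the matrices $\diag(A,I_{n-1})$ with $A\in\SL_2(\R)$. We regard $\SL_2(\R)$ as a subgroup of $\SU(H)$ in this way. It injects into $\PU(H)$ because $n\geq2$, and it acts on $\B_W\simeq\HH$ by M\"obius transformations.

The stabilizer $\Gamma_W$ of $W$ in $\Gamma$ acts freely on $\B_W$ and contains a finite-index subgroup of $\SL_2(\Z)$. Thus $Y_W=\Gamma_W\backslash\B_W$ has finite area. The closure $C_W\subset\Xb$ of its image is called a \emph{modular curve}. The following lemma is a general form of the computations in \cite[\S\S3--4]{MY}.

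\begin{lemma}\label{lem:modular}
If $Y_W$ has genus $g$ and $k$ cusps, then its smooth compactification is the normalization of $C_W$, and
\[
D\cdot C_W=k,\qquad 2L\cdot C_W=2g-2+k.
\]
Let $\mathcal W$ be a $\Gamma$-invariant set of rational planes whose geodesics $\B_W$ are pairwise disjoint. Then the curves $C_W$, $W\in\mathcal W$, are smooth and transverse to $D$, and different $\Gamma$-orbits give disjoint curves.
\end{lemma}

\begin{proof}
A cusp of $Y_W$ is represented by a cusp line $\C v\subset W$. An element of $\Gamma$ fixing $\C v$ preserves $\{\xi=\xi_W\}$ exactly when it is a vertical translation. So $q$ is also a local coordinate at the cusp of $Y_W$, and the map to $X$ extends there as $q\mapsto(\xi_W,q)$. This is an immersion transverse to $D$.

The map has degree one onto its image, because $\gamma\B_W$ meets $\B_W$ in at most one point for $\gamma\notin\Gamma_W$. This gives the first formula. The second is the equality case of \eqref{eq:schwarz}.

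The boundary point $(\xi_W,0)$ determines the pair $(W,\C v)$ up to $\Gamma$. Hence two different branches of modular curves never meet on $D$. The hypothesis on $\mathcal W$ excludes such a meeting in $X$.
\end{proof}

\begin{lemma}\label{lem:genus-zero}
Suppose that $Y_W$ has genus zero and $k$ cusps. Then $k\geq4$. If $k=4$, then $Y_W$ is isomorphic to $Y(3)$, $Y_0(8)$, $Y_1(5)$ or $Y_1(6)$. If $X$ is a congruence quotient, then $k\in\{4,6,8,10,12\}$.
\end{lemma}

\begin{proof}
Loops around the cusps generate $\Gamma_W$. They are represented by vertical translations $T_1,\ldots,T_k\in\SL_2(\Q)$ with $T_1\cdots T_k=I$. Two nontrivial unipotent elements of $\SL_2(\R)$ with different fixed lines have a product of trace different from $2$. This rules out $k=3$; compare \cite[Theorem~1.1]{DS}. Since $Y_W$ is hyperbolic, $k\geq4$.

The group $G=\langle T_1,\ldots,T_k\rangle\simeq\Gamma_W$ is the whole preimage of $\Gamma$ in $\SL_2(\R)$. It lies in $\SL_2(\Q)$ and is commensurable with $\SL_2(\Z)$, so it preserves a lattice in $\Q^2$. After conjugation in $\GL_2^+(\Q)$, it becomes a torsion-free subgroup of $\SL_2(\Z)$ with unipotent cusp stabilizers. Its image in $\PSL_2(\Z)$ has index $6(k-2)$.

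If $k=4$, the elliptic modular surface of $G$ is a semistable family over $\PP^1$ with four singular fibres. By Beauville's classification \cite{Bea}, it is the family attached to one of
\[
\Gamma(3),\quad \Gamma_0(9)\cap\Gamma_1(3),\quad \Gamma_1(4)\cap\Gamma(2),\quad \Gamma_0(8)\cap\Gamma_1(4),\quad \Gamma_1(5),\quad \Gamma_1(6).
\]
The first two groups are conjugate in $\GL_2^+(\Q)$. So are the next two, and they give $Y_0(8)$.

If $X$ is a congruence quotient, then $G$ is a congruence subgroup. By Sebbar \cite{Seb}, a torsion-free congruence subgroup of $\PSL_2(\Z)$ of genus zero has index $6$, $12$, $24$, $36$, $48$ or $60$. Index $6$ corresponds to $k=3$, which has been excluded.
\end{proof}

\section{Rational curves in every commensurability class}\label{sec:existence}

Fix a commensurability class, given by $K$ and $H$. An indefinite Hermitian form in at least three variables is isotropic over $K$. We may therefore assume that $H$ has the shape \eqref{eq:adapted}, and we put $W=\Span_\C\{e_1,e_2\}$. We begin with a test for neatness, in which $\overline\Z$ is the ring of algebraic integers.

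\begin{lemma}\label{lem:neat}
Let $N\geq5$ be an integer. Every group of matrices contained in $I+\sqrt N\Mat_{n+1}(\overline\Z)$ is neat.
\end{lemma}

\begin{proof}
The eigenvalues of an element and of its inverse lie in $1+\sqrt N\,\overline\Z$, which is closed under multiplication. Let $\zeta$ be a root of unity in this set. All conjugates of the algebraic integer $(\zeta-1)/\sqrt N$ have modulus at most $2/\sqrt N<1$. Hence $\zeta=1$.
\end{proof}

For $N\geq5$ consider the group
\[
G_N=\left\{\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\SL_2(\Z):\ N\text{ divides }c,\ (a-1)^2\text{ and }(d-1)^2\right\}.
\]

\begin{proposition}\label{prop:embedding}
Let $G\subset G_N$ be a congruence subgroup, with $N\geq5$, and let $s\geq1$. The given class contains a neat congruence quotient $X$ such that $\Xb$ has $s$ pairwise disjoint smooth modular curves with open part $G\backslash\HH$. Each is transverse to $D$, and its cusps lie on pairwise different components of $D$.
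\end{proposition}

\begin{proof}
For any multiple $m$ of $N$ with $\Gamma(m)\subset G$, put
\[
\Gamma_m=G\cdot\Gamma_H(m)\subset\SU(H,\OO_K).
\]
Conjugation by $\diag(\sqrt N,1,\ldots,1)$ carries both factors into $I+\sqrt N\Mat_{n+1}(\overline\Z)$. So $\Gamma_m$ is neat by Lemma~\ref{lem:neat}, and we identify it with its projective image. We first construct one curve on the quotient, arguing as in \cite[\S2]{MY}.

An element of $\Gamma_m$ preserving $W$ has the form $\diag(A,B)$. The matrix $B$ belongs to the finite integral unitary group of $H'$, so neatness gives $B=I$. Then $A\in\SL_2(\Z)$ is congruent modulo $m$ to an element of $G$, and so $A\in G$. Thus the stabilizer of $W$ is $G$.

The involution $\sigma=\diag(-I_2,I_{n-1})$ normalizes $\Gamma_m$ and fixes $\B_W$ pointwise. Suppose that $\gamma\in\Gamma_m$ and that $x,\gamma x\in\B_W$. The element $\gamma^{-1}\sigma\gamma\sigma^{-1}\in\Gamma_m$ fixes $x$ and is therefore trivial. So $\gamma$ preserves the eigenspace $W$ of $\sigma$. Distinct translates of $\B_W$ are thus disjoint, and Lemma~\ref{lem:modular} shows that $C_W$ is smooth and transverse to $D$.

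The cusp lines in $W$ are spanned by primitive vectors of $\Z^2$. Suppose that $\gamma v_1=\varepsilon v_2$ for two such vectors and some $\gamma\in\Gamma_m$. Then $\varepsilon\in\OO_K^\times$, and $gv_1\equiv\varepsilon v_2\pmod m$ for some $g\in G$. Since $v_2$ is primitive, $\varepsilon\in\Z+m\OO_K$. Nonreal elements of this ring have modulus greater than one, so $\varepsilon=\pm1$. Primitive vectors of $\Z^2$ that are congruent modulo $m$ are equivalent under $\Gamma(m)\subset G$. Hence $v_1$ and $v_2$ define the same cusp of $G\backslash\HH$. This proves the proposition for $s=1$, for every admissible $m$.

Now choose a prime $\ell>\max(s,m)$ that splits in $K$ and for which $H$ and $H^{-1}$ are $\ell$-integral. Reduce modulo a prime of $K$ above $\ell$. By strong approximation \cite[Theorem~7.12]{PR}, the resulting map $\Gamma_H(m)\to\SL_{n+1}(\F_\ell)$ is onto, and its kernel is $\Gamma_H(m\ell)$. Also $\Gamma(m)$ maps onto $\SL_2(\F_\ell)$. It follows that $\Gamma_{m\ell}$ is the preimage in $\Gamma_m$ of the block subgroup $\SL_2(\F_\ell)$.

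For $a\in\F_\ell^\times$, choose $\gamma_a\in\Gamma_H(m)$ reducing to $\diag(a,1,a^{-1},1,\ldots,1)$. This element normalizes $\Gamma_{m\ell}$, so it acts on the compactification of $X=\Gamma_{m\ell}\backslash\B$. Suppose that $\gamma\gamma_aW=\gamma_{a'}W$ with $\gamma\in\Gamma_{m\ell}$. Then $\gamma_{a'}^{-1}\gamma\gamma_a\in\Gamma_m$ stabilizes $W$ and so lies in $G$. Its third diagonal entry gives $a=a'$. The planes $\gamma_aW$ are therefore pairwise inequivalent under $\Gamma_{m\ell}$. Lemma~\ref{lem:modular}, applied to the $\Gamma_m$-orbit of $W$, shows that the $\ell-1\geq s$ curves $\gamma_a(C_W)\subset\Xb$ are pairwise disjoint.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
We apply Proposition~\ref{prop:embedding} to groups of genus zero. For $k=4$ take $\Gamma(3)\subset G_9$, or $\Gamma_0(8)\cap\Gamma_1(4)=G_8$, or $\Gamma_1(5)=G_5$, or $\Gamma_1(6)=G_6$. For $k=6,8,10,12$ take respectively
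\[
\Gamma_1(7)\subset G_7,\qquad\Gamma_1(9)\subset G_9,\qquad\Gamma_1(12)\subset G_{12},\qquad\Gamma(5)\subset G_5.
\]
By Lemma~\ref{lem:modular}, each of the resulting curves has $K_{\Xb}\cdot C=(n+1)(k-2)/2-k$.
\end{proof}

\section{Separation of short planes}\label{sec:separation}

From now on, $X$ is an arbitrary neat Picard modular variety with level structure $M$. We show that the complex geodesics joining nearby cusps have large disjoint neighborhoods.

\paragraph{Integral vectors.}
We need a ring $R\subset\Mat_{n+1}(K)$ that is finitely generated as a $\Z$-module, is normalized by $\Gamma$, and satisfies
\begin{equation}\label{eq:order}
t_vE_v\in MR\qquad\text{for every cusp line }\C v.
\end{equation}
If $M=1$, let $R$ be the $\Z$-span of the group generated by all the matrices $I+t_vE_v$. This group has entries in $K$, and a finite-index subgroup of it lies in $\SU(H,\OO_K)$. Its elements thus have bounded denominators, and $R$ is as required. If $M\geq2$, let $R=\Mat_{n+1}(\OO_K)$. Some scalar multiple $\varepsilon(I+t_vE_v)$ lies in $\Gamma_H(M)$. Its eigenvalue $\varepsilon$ is a unit of $\OO_K$ congruent to $1$ modulo $M$, and \eqref{eq:order} follows. In both cases $R$ is discrete in $\Mat_{n+1}(\C)$, and its elements have traces in $\OO_K$.

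Call a nonzero isotropic vector $v\in\C^{n+1}$ \emph{integral} if $E_v\in R$. Such a vector spans a cusp line, namely the image of $E_v$. On every cusp line choose one vector $v$ with $R\cap\R E_v=\Z E_v$, and let $\V$ be the set of chosen vectors. Up to scalars of modulus one, $\V$ is $\Gamma$-invariant and the integral vectors are the $\sqrt j\,v$ with $v\in\V$ and $j\in\Z_{\geq1}$. By \eqref{eq:order},
\begin{equation}\label{eq:width}
t_v\geq M\qquad(v\in\V).
\end{equation}

Let $x$ range over a compact set of positive vectors. A bound on $|h(x,v)|$ then bounds the isotropic vector $v$, and hence $E_v$. Since $R$ is discrete, the horoballs $\{y_v\geq\epsilon\}$, $v\in\V$, form a locally finite family for each $\epsilon>0$. In particular
\[
y=\max_{v\in\V}y_v
\]
is a continuous $\Gamma$-invariant function, given locally by a finite maximum. For a rational plane $W$ we also define
\[
y_W=\max_{v\in\V\cap W}y_v,\qquad \eta_W(x)=y_W(x_W),\qquad \rho_W(x)=\frac{\|x^\perp\|^2}{Q(x_W)}\in[0,1).
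\]
We have $Q(x)=(1-\rho_W)Q(x_W)$. Therefore
\begin{equation}\label{eq:projection}
y_v(x)=(1-\rho_W)\,y_v(x_W)\quad(v\in W),\qquad y_W=(1-\rho_W)\eta_W .
\end{equation}

The discriminant enters only through the next lemma.

\begin{lemma}\label{lem:gap}
Let $u,v$ be nonproportional integral vectors spanning $W$. Then $|h(u,v)|^2$ is a positive integer, and every integral vector $p\notin W$ satisfies
\[
\|p^\perp\|^2\geq\frac{\sqrt\Delta}{|h(u,v)|^2}.
\]
\end{lemma}

\begin{proof}
The definition of $E_v$ gives
\[
\tr(E_uE_v)=-|h(u,v)|^2,\qquad \tr(E_uE_vE_p)=i\,h(u,p)h(p,v)h(v,u).
\]
Both numbers lie in $\OO_K$. The first is real and nonzero, which proves the first claim. The Gram determinant of the isotropic vectors $u,v,p$ is
\[
2\re\bigl(h(u,p)h(p,v)h(v,u)\bigr)=2\im\tr(E_uE_vE_p)\in\sqrt\Delta\,\Z .
\]
Replacing $p$ by $p^\perp$ shows that it also equals $|h(u,v)|^2\|p^\perp\|^2$, which is positive.
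\end{proof}

Define the \emph{depth} $d_W\geq1$ of a rational plane as the minimum of $|h(u,v)|$ over nonproportional integral vectors $u,v\in W$.

\begin{lemma}\label{lem:plane}
Let $W$ be a rational plane of depth $d$.
\begin{enumerate}
\item[(a)] For distinct $u,v\in\V\cap W$, we have $y_uy_v\leq d^{-2}$ on $\B_W$.
\item[(b)] We have $\eta_W\geq\sqrt3/(2d^2)$ everywhere.
\item[(c)] For every $w\in\V\cap W$ there is an integral vector $p\in W$ with $0<|h(p,w)|^2\leq d^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), write $x=\alpha u+\alpha'v$. Then $Q(x)\leq2|\alpha\alpha'|\,|h(u,v)|$ and $|h(x,u)h(x,v)|=|\alpha\alpha'|\,|h(u,v)|^2$. So $y_u(x)y_v(x)\leq|h(u,v)|^{-2}\leq d^{-2}$.

For the other parts, put $\nu=d^2\in\Z$ and choose integral vectors $u,v\in W$ with $h(v,u)=id$. For real $(a,b)\neq(0,0)$ set $p(a,b)=au+bv/d$. Up to scalars of modulus one, these are all the nonzero isotropic vectors of $W$. Direct computation gives
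\[
|h(p(a,b),p(a',b'))|=|ab'-a'b|,\qquad
E_{p(a,b)}=a^2E_u+\frac{b^2}{\nu}E_v+\frac{ab}{\nu}(E_uE_v-E_vE_u).
\]
Consequently, for integers $a,b$ and $j\geq1$,
\begin{equation}\label{eq:integral}
\sqrt j\,p(a,b)\text{ is integral if }\nu\mid jb.
\end{equation}

A point of $\B_W$ is represented by $\tau u+v/d$ with $\tau\in\HH$. Its height with respect to $p(a,b)$ is $\im\tau/|a-b\tau|^2$. By the usual fundamental domain of $\SL_2(\Z)$, this is at least $\sqrt3/2$ for some coprime integers $a,b$. Since $\sqrt\nu\,p(a,b)$ is integral, (b) follows.

For (c), we may write $w=p(a_0,b_0)$. Pair $w$ with the integral vectors $d\,p(1,0)$, $d\,p(0,1)$ and $d\,p(1,1)$. Lemma~\ref{lem:gap} shows that $b_0^2$, $a_0^2$ and $(a_0-b_0)^2$ are rational. Hence $w=\sqrt\mu\,p(a,b)$ with coprime integers $a,b$ and $\mu>0$. Put $e=\gcd(b,\nu)$. Since $w\in\V$, statement \eqref{eq:integral} gives $\mu\leq\nu/e$.

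There are two candidates for $p$. First choose integers with $ab'-a'b=1$. The vector $p=\sqrt\nu\,p(a',b')$ is integral and has $0<|h(p,w)|^2\leq\nu^2/e$. Next, since $\gcd(a\nu,b)=e$, we can choose integers with $\nu\mid b'$ and $ab'-a'b=e$. The vector $p=p(a',b')$ is integral and has $0<|h(p,w)|^2\leq\nu e$. The product of the two bounds is $\nu^3$, so one of them is at most $\nu^{3/2}=d^3$.
\end{proof}

\paragraph{Tubes.}
Fix a real number $c$ with
\begin{equation}\label{eq:c}
1<c<\Delta^{1/8},\qquad c^2\notin\Z.
\end{equation}
A rational plane is \emph{short} if $d_W<c$. Its \emph{tube} is the following closed neighborhood of $\B_W$:
\[
T_W=\left\{x\in\B:\ \rho_W\leq1-\frac{d_W}{c},\quad \rho_W\,\eta_W\leq\frac1{d_W}-\frac1c\right\}.
\]

\begin{proposition}\label{prop:tubes}
The short planes form finitely many $\Gamma$-orbits. Their tubes are pairwise disjoint and form a locally finite family. Moreover, $y=y_W$ on a neighborhood of $T_W$.
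\end{proposition}

\begin{proof}
We first compare the heights on a tube. Let $x\in T_W$, and write $d=d_W$ and $\rho_W(x)=\theta^2$ with $0\leq\theta<1$. Then $d\leq c(1-\theta^2)$. By \eqref{eq:projection} and Lemma~\ref{lem:plane}(b),
\begin{equation}\label{eq:near}
y_W(x)\geq\frac dc\cdot\frac{\sqrt3}{2d^2}>\frac{\sqrt3}{2c^2}.
\end{equation}
Let $p\in\V\setminus W$. As $p$ is isotropic, $Q(p_W)=\|p^\perp\|^2>0$. The reverse Cauchy--Schwarz inequality in $W$ and the ordinary one in $W^\perp$ give
\[
|h(x,p)|\geq|h(x_W,p_W)|-|h(x^\perp,p^\perp)|\geq(1-\theta)\,Q(x_W)^{1/2}\,\|p^\perp\|.
\]
We combine this with Lemma~\ref{lem:gap}, with $(1+\theta)^3(1-\theta)\leq27/16$, and with $\sqrt\Delta>c^4$. The result is
\begin{equation}\label{eq:far}
y_p(x)\leq\frac{d^2}{2\sqrt\Delta}\cdot\frac{1+\theta}{1-\theta}\leq\frac{c^2(1+\theta)^3(1-\theta)}{2\sqrt\Delta}<\frac{27}{32c^2}.
\end{equation}
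Since $27/32<\sqrt3/2$, every $w\in\V$ with $y_w(x)=y(x)$ lies in $W$. The maximum defining $y$ is locally finite, so $y=y_W$ near $x$. In the coordinates at such a vector $w$, formula \eqref{eq:perp} gives
\begin{equation}\label{eq:radius}
\|\xi(x)-\xi_W\|^2=2\rho_W(x)\eta_W(x)\leq2\Bigl(\frac1d-\frac1c\Bigr).
\end{equation}

Next let $W\neq W'$ be short planes containing a common vector $w\in\V$, with depths $d\geq d'$. Choose $p\in W'$ as in Lemma~\ref{lem:plane}(c). Then $p\notin W$, and $\xi(p)=\xi_{W'}$ in the coordinates at $w$. By \eqref{eq:perp} and Lemma~\ref{lem:gap},
\begin{equation}\label{eq:spacing}
\|\xi_W-\xi_{W'}\|^2\geq\frac{\sqrt\Delta}{d^2d'^3}>\frac1c.
\end{equation}
The stabilizer of $\C w$ acts cocompactly on the $\xi$-space by translations, so the short planes through $w$ form finitely many orbits. There are finitely many cusps, and the first assertion follows.

Suppose that $T_W$ meets a given compact set. By \eqref{eq:near}, there are finitely many possibilities for the vector $w$ in \eqref{eq:radius}. For each of them, \eqref{eq:radius} and \eqref{eq:spacing} leave finitely many possibilities for $W$. This proves local finiteness.

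Finally, suppose that $x\in T_W\cap T_{W'}$ with $W\neq W'$ and $d\geq d'$. A vector $w\in\V$ with $y_w(x)=y(x)$ lies in both planes. Write $d=c\alpha$ and $d'=c\alpha'$, so that $0<\alpha'\leq\alpha<1$. We apply \eqref{eq:spacing}, and then \eqref{eq:radius} for both planes:
\begin{align*}
\sqrt\Delta&\leq d^2d'^3\|\xi_W-\xi_{W'}\|^2\leq4d^2d'^3\Bigl(\frac1d-\frac1c+\frac1{d'}-\frac1c\Bigr)\\
&=4c^4\bigl(\alpha\alpha'^3(1-\alpha)+\alpha^2\alpha'^2(1-\alpha')\bigr)\\
&\leq4c^4\bigl(\alpha^4(1-\alpha)+\alpha'^2(1-\alpha')\bigr)
\leq4c^4\Bigl(\frac{256}{3125}+\frac4{27}\Bigr)<c^4.
\end{align*}
This contradicts \eqref{eq:c}.
\end{proof}

\section{The singular metric}\label{sec:metric}

We keep the number $c$ from \eqref{eq:c} and construct a metric on $L$ with poles along $D$ and along the short modular curves. Consider the nonnegative $C^1$ function
\[
\psi(t)=\begin{cases}0,&0<t\leq1,\\ t-1-\log t,&t\geq1.\end{cases}
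\]
For a nonzero isotropic vector $v$ and $\kappa>0$, the function
\begin{equation}\label{eq:model}
-\log Q-\psi(\kappa y_v)
\end{equation}
is plurisubharmonic on the cone $\{Q>0\}$. Indeed, it differs by a pluriharmonic function from $\chi(y_v)$, where $\chi(t)=-\log t-\psi(\kappa t)$. The function $\chi$ is convex and decreasing because $\chi'(t)=-\max(1/t,\kappa)$, and $-y_v$ is plurisubharmonic by \eqref{eq:height}. This is the tangent-line potential of \cite[\S3]{BT}.

\begin{proposition}\label{prop:potential}
There is a continuous $\Gamma$-invariant function $\varphi:\B\to[-\infty,0]$ such that
\begin{enumerate}
\item[(a)] $\varphi-\log Q$ is plurisubharmonic on $\{Q>0\}$;
\item[(b)] $\varphi\leq-\psi(cy)$;
\item[(c)] $\varphi=-\infty$ exactly on the geodesics $\B_W$ with $W$ short.
\end{enumerate}
\end{proposition}

\begin{proof}
We first treat one short plane $W$. Write $d,\rho,\eta$ for $d_W,\rho_W,\eta_W$, and put $\beta_0=c/d>1$. For $\beta>1$ define
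\[
F_\beta=\log(1-\rho)+(\beta-1)\log\rho+\beta\log\beta-(\beta-1)\log(\beta-1)-\beta\,\psi\Bigl(\frac{c\eta}{\beta}\Bigr).
\]
Up to an additive constant, $F_\beta-\log Q$ equals
\[
\beta\Bigl[-\log Q(x_W)-\psi\Bigl(\frac{c\eta}{\beta}\Bigr)\Bigr]+(\beta-1)\log\|x^\perp\|^2 .
\]
We claim that this is plurisubharmonic when $\beta>\beta_0$. The last term is plurisubharmonic, so consider the bracket. Near a point where $c\eta<\beta$, it equals $-\log Q(x_W)$. At a point where $c\eta\geq\beta$ we have $\eta>1/d$. By Lemma~\ref{lem:plane}(a), a single vector $v$ then attains the maximum defining $\eta$. Near such a point, the bracket is the pullback of a function \eqref{eq:model} under the linear map $x\mapsto x_W$. This proves the claim.

Set $\varphi_W=\sup_{\beta>\beta_0}F_\beta$. We compute this envelope. At a point with $\rho>0$,
\[
\frac{\partial F_\beta}{\partial\beta}=\log\frac{\rho\max(\beta,c\eta)}{\beta-1}.
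\]
So $F_\beta$ increases for $1<\beta\leq\beta_*$ and decreases for $\beta\geq\beta_*$, where
\[
\beta_*=\max\Bigl(\frac1{1-\rho},\ 1+c\rho\eta\Bigr).
\]
Recall that $y_W=(1-\rho)\eta$. If $cy_W\leq1$, then $\beta_*=1/(1-\rho)\geq c\eta$, and substitution gives $F_{\beta_*}=0$. If $cy_W\geq1$, then $\beta_*=1+c\rho\eta\leq c\eta$, and
\[
F_{\beta_*}=\log(1-\rho)-(\beta_*-1)\log(c\eta)-c\eta+\beta_*+\beta_*\log(c\eta)=\log(cy_W)+1-cy_W .
\]
In both cases $F_{\beta_*}=-\psi(cy_W)$. The condition $\beta_*\leq\beta_0$ is exactly the definition of $T_W$. Hence
\begin{equation}\label{eq:envelope}
\varphi_W=F_{\beta_0}\leq-\psi(cy_W)\ \text{ on }T_W,\qquad \varphi_W=-\psi(cy_W)\ \text{ outside }T_W .
\end{equation}
The formula $\varphi_W=F_{\max(\beta_0,\beta_*)}$ also holds where $\rho=0$. It shows that $\varphi_W$ is continuous and equals $-\infty$ exactly on $\B_W$. A continuous supremum of plurisubharmonic functions is plurisubharmonic, so $\varphi_W-\log Q$ is plurisubharmonic.

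Now define $\varphi=\varphi_W$ on each tube $T_W$, and $\varphi=-\psi(cy)$ outside the tubes. By Proposition~\ref{prop:tubes} and \eqref{eq:envelope}, this function is well defined, and $\varphi=\varphi_W$ on a whole neighborhood of $T_W$. It is continuous and $\Gamma$-invariant. It satisfies (b) and (c), and it satisfies (a) near every tube.

It remains to check (a) near a point $x$ outside the union of the tubes, which is a closed set. If $cy(x)<1$, then $\varphi=0$ near $x$. If a single $v\in\V$ attains $y(x)$, then $\varphi-\log Q$ has the form \eqref{eq:model} near $x$. We show that no other case occurs.

Suppose that $y_u(x)=y_v(x)=y(x)\geq1/c$ for distinct $u,v\in\V$, and let $W$ be their span. By \eqref{eq:projection} and Lemma~\ref{lem:plane}(a), we have $\eta_W(x)\leq1/d_W$. Therefore, at $x$,
\[
\frac1c\leq y\leq\frac{1-\rho_W}{d_W},\qquad \rho_W\eta_W=\eta_W-y\leq\frac1{d_W}-\frac1c .
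\]
Since $d_W^2$ is an integer and $c^2$ is not, $W$ is short. The two inequalities then say that $x\in T_W$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:positivity}]
Put $t=r/(n+1)$, so that $K_{\Xb}+D-rD=(n+1)(L-tD)$. Choose a rational number $t'>t$ such that $c=4\pi t'/M$ satisfies \eqref{eq:c}.

The Bergman metric induces a metric on the $\Q$-line bundle $L|_X$. Its local weights are $-\log Q$, evaluated on local holomorphic lifts to the cone. Multiply this metric by $e^{-\varphi}$. By Proposition~\ref{prop:potential}(a), the new weights are plurisubharmonic on $X$.

We examine them at the cusp of $v\in\V$. The frame $d\xi_1\wedge\cdots\wedge d\xi_{n-1}\wedge dq/q$ of $K_{\Xb}+D$ has squared Bergman norm equal to a constant times $y_v^{n+1}$. Up to a constant, the new weight on $L$ is thus $\varphi-\log y_v$. Near a point of $D$ we have $cy_v\geq1$, so Proposition~\ref{prop:potential}(b) and \eqref{eq:height} give
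\[
\varphi-\log y_v\leq-cy_v+1+\log c=\frac{c\,t_v}{4\pi}\log|q|^2+O(1).
\]
By \eqref{eq:width}, $ct_v/4\pi\geq t'$. The induced weight $\varphi-\log y_v-t'\log|q|^2$ on $L-t'D$ is therefore locally bounded above, and it extends plurisubharmonically across $D$.

So $L-t'D$ has a singular metric of nonnegative curvature. In particular it is pseudoeffective. The class $L-tD$ lies strictly between it and an ample class $L-\epsilon D$, and is therefore big.

Let $C\not\subset D$ be an irreducible curve that is not of the form $C_W$ with $W$ short. By Proposition~\ref{prop:potential}(c), the weights pull back to subharmonic functions on the normalization of $C$ that are not identically $-\infty$. Hence $(L-t'D)\cdot C\geq0$. Together with $L\cdot C>0$, this gives $(L-tD)\cdot C>0$. For a curve $C\subset D$ we have $(L-tD)\cdot C=-tD\cdot C>0$.

The only possible exceptions are thus the curves $C_W$ with $W$ short. By Proposition~\ref{prop:tubes} and Lemma~\ref{lem:modular}, they are finite in number, smooth, pairwise disjoint and transverse to $D$.
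\end{proof}

\section{The sharp slope and the classification of rational curves}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:slope}]
We assume only that $M\Delta^{1/8}>\pi$. Choose $t$ with $1/4<t<M\Delta^{1/8}/4\pi$, and let $S$ be the set of irreducible curves with $(L-tD)\cdot C\leq0$. By Theorem~\ref{thm:positivity}, the class $4L-D$ is big, and $S$ is a finite set of smooth disjoint modular curves. Since $L$ is nef, $(4L-D)\cdot C>0$ for every irreducible curve $C\notin S$.

For a modular curve $C$ of genus $g$ with $k\geq1$ cusps, Lemma~\ref{lem:modular} gives
\[
(4L-D)\cdot C=4g-4+k.
\]
By Lemma~\ref{lem:genus-zero} this number is nonnegative. It vanishes only for $(g,k)=(0,4)$, and then $C\cap X$ is one of the four listed curves. Hence $4L-D$ is nef. Conversely, the closure $C$ of any totally geodesic four-punctured sphere has $L\cdot C=1$ and $D\cdot C\geq4$, so nefness forces $(4L-D)\cdot C=0$.

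The sum of an ample class and a nef class is ample, and $L-\epsilon D$ is ample for small $\epsilon>0$. It follows that $L-t_1D$ is ample for all $0<t_1<1/4$. This is the stated range of $r$.

Finally, suppose that no curve has degree zero. Since $S$ is finite, there is $t_2\in(1/4,t)$ such that $L-t_2D$ is positive on every member of $S$. It is positive on all other curves as well, so it is nef. Hence $L-\frac14D$ is ample.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all-rational}]
We assume only that $M\Delta^{1/8}>2\pi$. Let $C\not\subset D$ be an irreducible curve of geometric genus $g\leq1$. By \eqref{eq:schwarz},
\[
2L\cdot C\leq2g-2+k\leq k\leq D\cdot C.
\]
So $C$ is one of the exceptions in Theorem~\ref{thm:positivity} for $r=(n+1)/2$. This proves all assertions but the last. The abelian varieties in $D$ contain no rational curves, so the last assertion follows from Lemma~\ref{lem:genus-zero}.
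\end{proof}

We close by showing that the hypothesis on $\Delta$ in Theorem~\ref{thm:all-rational} cannot be dropped.

\begin{proposition}\label{prop:seven}
For every $n\geq2$ there is a neat congruence Picard modular variety $X$ of dimension $n$ over $K=\Q(i\sqrt7)$ and a rational curve $C\subset\Xb$ such that $C\cap X$ is not totally geodesic.
\end{proposition}

\begin{proof}
Consider the rank-three hypergeometric local system on $\PP^1\setminus\{0,1,\infty\}$ with parameters $(\frac17,\frac27,\frac47)$ and $(\frac37,\frac57,\frac67)$. Put $\omega=(-1+i\sqrt7)/2$. By \cite[\S3]{BH}, its monodromy group is irreducible and is generated by the companion matrices $A,B\in\SL_3(\OO_K)$ of
\[
T^3-\omega T^2+\overline\omega T-1\qquad\text{and}\qquad T^3-\overline\omega T^2+\omega T-1.
\]
The local monodromies at $0$ and $\infty$ have order $7$. The one at $1$ is conjugate in this group to $(A^{-1}B)^{\pm1}$. Since $\omega-\overline\omega=i\sqrt7$, we have $A^{-1}B\equiv I\pmod{i\sqrt7}$.

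Fedorov \cite[Theorem~1]{Fed} shows that an irreducible hypergeometric system with increasing parameters $\alpha_j,\beta_j\in[0,1)$ underlies a polarized complex variation of Hodge structures. Up to a shift, its Hodge number $h^p$ counts the indices $l$ with $\#\{j:\alpha_j<\beta_l\}-l=p$. Here these differences are $1,1,0$. So there are two adjacent Hodge bundles, of ranks $1$ and $2$.

If necessary we pass to the conjugate variation, which interchanges $A$ and $B$. We may then assume that the Hodge bundle of rank one is a holomorphic subbundle. By irreducibility, the invariant Hermitian form is unique up to a real scalar. It can thus be represented by a matrix $H_0$ over $K$ of signature $(1,2)$. The Hodge line defines an equivariant holomorphic period map to the ball of $H_0$.

Put $H=H_0\oplus(-I_{n-2})$. Let $\Gamma$ be the principal congruence subgroup of level $i\sqrt7$ in $\SU(H,\OO_K)$. It is neat by Lemma~\ref{lem:neat}. Pull the variation back by $z\mapsto z^7$. The monodromy becomes trivial at $0$ and $\infty$, and the bounded period map extends across these points. The remaining local monodromies lie in $\Gamma$. We obtain a holomorphic map
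\[
\PP^1\setminus\{z^7=1\}\longrightarrow X=\Gamma\backslash\B,
\]
which is algebraic by Borel's theorem \cite{Bor}. The linear span of the period image is invariant under $A$ and $B$, so it is all of $\C^3$. Hence the map is nonconstant, and its lift lies in no complex geodesic. The closure of its image is the required curve.
\end{proof}

\end{document}
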